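\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathcal{B}}

\begin{document}

\title{Finite-time blow-up for the repulsive Vlasov-Poisson-Fokker-Planck system with a confining potential in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that smooth solutions of the repulsive Vlasov-Poisson-Fokker-Planck system can become singular in finite time when the dimension is large enough. The result holds for all values of the friction and diffusion parameters, with a harmonic confining potential or without confinement, and there is no forcing. The initial datum is a smooth probability density. All its derivatives are integrable, with a number of moments proportional to the dimension. The charge density and the electric field become unbounded at the origin. Diffusion erases small scales placed in the datum, so the solution has to create them. It does so through a sequence of electrostatic lenses, each of which builds a thinner and stronger one. The proof combines estimates on stochastic characteristics with a fixed point argument.
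\end{abstract}
\tableofcontents

\section{Introduction}

We ask whether large solutions of the Vlasov-Poisson-Fokker-Planck system
\begin{equation}\label{VPFP}
\begin{cases}
\partial_t f+v\cdot\nabla_x f-(\nabla_x V+\nabla_x \phi)\cdot \nabla_v f=\nu\,\mathrm{div}_v(vf)+\sigma\Delta_v f, \quad x,v\in\R^d,\ t>0,\\
-\Delta_x\phi=\rho:=\displaystyle\int_{\R^d}f\,dv,\qquad f_{|t=0}=f_0,
\end{cases}
\end{equation}
stay regular. Here $f\ge0$ is the phase space density of charged particles in a thermal bath, $\phi$ is their electrostatic potential, and $V$ is an external potential. Several features of the model oppose concentration: the particles repel each other, friction slows them down, diffusion smooths $f$, and the free energy decreases. Moreover, $f$ is bounded on bounded time intervals by the maximum principle.

In low dimensions these effects suffice. For $V=0$, global classical solutions in dimension $d\le2$ are due to Degond \cite{Deg} and to Victory and O'Dwyer \cite{VO}, who also obtained local solutions in higher dimensions. Bouchut \cite{Bou} settled $d=3$: the field stays bounded on bounded time intervals if $f_0\in L^1\cap L^\infty$ has a velocity moment of order larger than $6$. For the collisionless system, global regularity was proved by Pfaffelmoser \cite{Pf} and by Lions and Perthame \cite{LP} for $d=3$, and recently by Katriadakis \cite{Kat} for $d=4$ in the repulsive case.

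With a confining potential, Bouchut and Dolbeault \cite{BD} proved convergence to equilibrium under a priori bounds on the solution. H\'erau and Thomann \cite{HT} obtained global solutions and an exponential rate for weak coupling in dimensions two and three, and Addala, Dolbeault, Li and Tayeb \cite{ADLT} treated the linearized system. Toshpulatov \cite{Tosh} showed that the linearized system is regularizing and exponentially stable in every dimension $d\ge3$. He deduced global well-posedness near equilibrium for $d=3$ (see also Gervais and Herda \cite{GH}) and raised the question of large data.

For attractive forces and $d\ge4$, virial arguments give singularities; see Horst \cite{Horst} and, with diffusion, Choi and Jeong \cite{CJ}. These arguments fail for the repulsive sign. Repulsive collisionless solutions can concentrate strongly, as shown by Ben-Artzi, Calogero and Pankavich \cite{BCP}, but their solutions are global. We know of no earlier example of blow-up for \eqref{VPFP}, with $\sigma>0$, in a class where the system is locally well posed.

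We give such an example in all sufficiently high dimensions. Thus, unlike the linear theory of \cite{Tosh}, global regularity for large data does not hold in every dimension.

The main obstacle is the diffusion. By time $t$ it has erased the spatial structure of $f_0$ below the scale $t^{3/2}$, so the small scales of a singularity cannot be prepared in the datum. Our solution produces them itself. The idea of blow-up by a machine which builds a smaller and faster copy of itself is taken from Tao's work on an averaged Navier-Stokes equation \cite{Tao}. Constructions with infinitely many separated scales were also used by C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}. Our building block, a charged ring acting as a converging lens, is classical in electron optics.

Section 2 states the results and describes the mechanism. Section 3 contains the local theory, estimates for the Poisson equation and the geometry of the construction. In Section 4 we study the linear equation in a prescribed field and show that lenses reproduce themselves. Section 5 treats the nonlinear system.

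\section{Setting and main results}

\begin{assumption}\label{ass}
$\sigma>0$, $\nu\ge0$ and $V(x)=\gamma|x|^2/2$ with $\gamma\ge0$.
\end{assumption}

For $\gamma>0$ this is the model case of the potentials in \cite{Tosh}. Let $\X$ be the space of functions on $\R^{2d}$ with finite norm
\[
\|f\|_{\X}:=\int_{\R^{2d}}\|f\|_{L^\infty(B_1(x,v))}\,dx\,dv .
\]
It contains $W^{2d,1}(\R^{2d})$, and
\begin{equation}\label{Xfield}
\|\rho\|_{L^1\cap L^\infty}+\|\nabla_x\phi\|_{L^\infty}\le C_d\|f\|_{\X}.
\end{equation}
Let $\mathcal S(t)$ be the semigroup of \eqref{VPFP} without the term $\nabla_x\phi$. A \emph{mild solution} is a solution of
\begin{equation}\label{mild}
f(t)=\mathcal S(t)f_0+\int_0^t\mathcal S(t-s)\,\mathrm{div}_v(f\nabla_x\phi)(s)\,ds .
\end{equation}
The first theorem is standard. It fixes the class in which blow-up is understood.

\begin{theorem}[\textbf{Local well-posedness}]\label{th:local}
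Let $d\ge3$, let Assumption \ref{ass} hold, and let all derivatives of $f_0$ of order $\ge0$ belong to $L^1(\R^{2d})$. Then \eqref{VPFP} has a unique maximal mild solution $f\in L^\infty_{loc}([0,t_{max});\X)$. It is smooth, and all derivatives of $f(t)$ belong to $\X$. If $t_{max}<\infty$, then $\|\nabla_x\phi(t)\|_{L^\infty}$ is unbounded on $[0,t_{max})$.
\end{theorem}

\begin{theorem}[\textbf{Finite-time blow-up}]\label{th:main}
There is an absolute constant $C_0$ with the following property. Let $q\ge2$, $d\ge C_0q$, and let Assumption \ref{ass} hold. Then there is a probability density $f_0\in C^\infty(\R^{2d})$ with
\begin{equation}\label{data}
\int_{\R^{2d}}(1+|x|+|v|)^q\,|\partial^\alpha_{x,v}f_0|\,dx\,dv<\infty\qquad\text{for every multi-index }\alpha,
\end{equation}
for which $t_{max}<\infty$. Moreover, there are times $t_n\nearrow t_{max}$ such that, for every $\varepsilon>0$,
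\[
\sup_{|x|\le\varepsilon}\rho(t_n,x)\to\infty\qquad\text{and}\qquad\sup_{|x|\le\varepsilon}|\nabla_x\phi(t_n,x)|\to\infty .
\]
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The datum is bounded and has finite energy and entropy. For $q>6$ it satisfies the hypotheses under which \cite{Bou} gives global regularity when $d=3$ and $V=0$.
\item The singularity is a nonlinear effect. If $\nabla_x\phi$ is replaced by any bounded force, the solution stays in $\X$ and its density is bounded on every bounded time interval.
\item The constant $C_0$ is computable but very large, and we do not identify the first dimension in which blow-up occurs. The datum has polynomial tails, and the proof uses them. Data with Gaussian tails, as in \cite{Tosh}, are not covered.
\end{enumerate}
\end{remark}

Here is the mechanism. Write $x=(y,z)\in\R^7\times\R^m$. The solution is invariant under rotations of $(z,v_z)$. A cloud of charge which is hollow in $z$ and has a concave profile in $y$ is a converging lens in the $z$ directions. The datum contains infinitely many generations of fast and very dilute packets. Except for the first, they have no structure below the unit scale.

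A packet which crosses a lens has its central part compressed by a factor $K$ in each $z$ direction. Its density grows by about $K^m$, which for large $m$ outweighs all other losses. Many compressed packets then meet for a short time and form the next lens. They are of two kinds. \emph{Wall} packets form the hollow cloud. \emph{Core} packets form a thin charged rod on its axis. The rod expels the innermost particles of the following generation, so that the following wall is hollow again. It also disperses the lens after use. Finally, each generation sends one compressed packet, the \emph{probe}, to the origin.

\section{Preliminaries}

\subsection{Local well-posedness}

\begin{proof}[\textbf{Proof of Theorem \ref{th:local}}]
Let $e^{tA}$ be the flow of $\dot x=v$, $\dot v=-\gamma x-\nu v$. Then $\mathcal S(t)$ is the push-forward by $e^{tA}$, followed by convolution with a Gaussian. For $t\le1$ its covariance is comparable to $\mathrm{diag}(t^3I,tI)$. Hence, in $\X$ and in $L^1$, and on bounded time intervals, $\mathcal S(t)$ is bounded and $\mathcal S(t)\,\mathrm{div}_v$ has norm $O(t^{-1/2})$. By \eqref{Xfield} and the contraction principle, \eqref{mild} has a unique maximal solution. The Gr\"onwall inequality with kernel $t^{-1/2}$ gives the continuation criterion.

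The equation is quadratic, so the solution depends smoothly on $f_0\in\X$ on compact subintervals of $[0,t_{max})$. The map $h\mapsto f_0(\cdot+h)$ is smooth from $\R^{2d}$ to $\X$, and the corresponding solution is $f(t,\cdot+e^{tA}h)$. Thus all derivatives of $f(t)$ are in $\X$. Regularity in time follows from the equation.
\end{proof}

\subsection{Removing the potential and the friction}\label{sec:red}

We use the classical lens transform. Let $\ddot\alpha+\nu\dot\alpha+\gamma\alpha=0$, $\alpha(0)=1$, $\dot\alpha(0)=0$, and for small $t$ set
\[
\tilde x=x/\alpha,\qquad \tilde v=e^{\nu t}(\alpha v-\dot\alpha x),\qquad d\tilde t=e^{-\nu t}\alpha^{-2}dt .
\]
This is the identity at $t=0$. Dropping the tildes, the stochastic characteristics of \eqref{VPFP} become
\begin{equation}\label{char}
\dot x=v,\qquad v(t)=v(0)+\int_0^tE(s,x(s))\,ds+\beta(t),\qquad E=E[\rho]:=-c(t)\nabla\phi_{\rho(t)} .
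\end{equation}
Here $\phi_\rho=G_d*\rho$, where $G_d$ is the fundamental solution of $-\Delta$ on $\R^d$. The coefficient $c$ is $e^{2\nu t}\alpha^{4-d}$ expressed in the new time, and $\beta$ is a Brownian motion with a smooth deterministic time change. We work on a short interval $[0,t_*]\subset[0,1]$ on which $c\in[1/2,2]$. The variable $\|\beta\|:=\sup_{[0,t_*]}|\beta|$ has Gaussian tails.

\subsection{The Poisson equation}

From now on $d=7+m$ and $x=(y,z)\in\R^7\times\R^m$. We call a function or a vector field \emph{symmetric} if it is invariant, respectively equivariant, under the action of $O(m)$ on $z$. The $z$-component of a symmetric vector field is parallel to $z$. A bar denotes the average in $z$ over the ball $\{|z|\le r\}$.

\begin{lemma}\label{lem:Poisson}
Let $\rho,\rho'\ge0$. The following hold with constants depending only on $d$.
\begin{itemize}
\item[(i)] $|\nabla\phi_\rho(x)|\lesssim\|\rho\|_{L^\infty(B_1(x))}+\langle x\rangle^{-2}\int\langle x'\rangle^2\rho(x')\,dx'$.
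\item[(ii)] Let $\rho,\rho'$ have $L^1$ and $L^\infty$ norms at most $A$, and let them be the marginals of a positive measure carried by $\{|x-x'|\le\varepsilon\}$. Then $\|\nabla\phi_\rho-\nabla\phi_{\rho'}\|_{L^\infty}\lesssim A\varepsilon(1+\log_+\varepsilon^{-1})$. In particular, $\nabla\phi_\rho$ is log-Lipschitz.
\item[(iii)] If $\rho\in C_c^\infty$ is symmetric and $r=|z|$, then $-\nabla_z\phi_\rho=\frac zm\big(\bar\rho+\overline{\Delta_y\phi_\rho}\big)$.
\end{itemize}
\end{lemma}
\begin{proof}
For (i), split the convolution at distance $1$. For (ii), the charges within distance $3\varepsilon$ of the given point contribute $O(A\varepsilon)$, and for the others we use $|\nabla^2G_d|\lesssim|x|^{-d}$. Part (iii) is the divergence theorem in $z$ applied to $-\Delta_z\phi_\rho=\rho+\Delta_y\phi_\rho$.
\end{proof}

\subsection{Scales, sites and packets}

Let $\delta>0$ be small and let $N_{n+1}=N_n^{1+\delta}$ for $n\ge-1$. With $N=N_n$, the scales of generation $n$ are
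\begin{gather*}
K=N^\delta,\qquad \ell=N^{-1},\qquad \mu=K^{-1/m},\qquad w=K^2,\qquad J=2\lceil N^{100}\rceil,\\
T=N^{-100},\qquad R=N^{300},\qquad L=RT,\qquad S=R/N,\qquad \tau=N^{-260}.
\end{gather*}
A lens has radius $\ell$ in $z$ and width $w$ in $y$. Its $J^3$ packets fly for a time $T$ at speed about $R$, and their relative speeds are at most of order $S$. We omit the index $n$ when possible and use the subscripts $\pm$ for $n\pm1$. Note that $\ell_+=\ell/K$ and $\mu^m=1/K$.

\emph{Conventions.} Exponents $C$ are absolute constants, independent of $\delta$ and $m$. We write $A=K^{O(1)}B$ if $K^{-C}B\lesssim A\lesssim K^CB$; for example, $N_\pm=K^{O(1)}N$. The parameters are chosen in the following order.
\begin{enumerate}
\item We take $\delta$ so small that each of the finitely many factors $K^C$ below is at most $N^{1/10}$.
\item We call a quantity \emph{negligible} if it is $\lesssim N^CK^{-m/2}$; for example, $K_-^{-m}$ is negligible. We take $m$ so large that all the negligible quantities below are $\lesssim R^{-q-10}$. This amounts to $d\ge C_0q$.
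\item We take $N_0$ large. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $d,\nu,\sigma,\gamma$, but not on $n$ or $N_0$.
\end{enumerate}

Set $t_{-1}=0$, $t_n=t_{n-1}+T_n$, $t_*=\lim t_n$ and $W_n=[t_n-\tau_n,t_n+\tau_n]$. Set $Y_{-1}=L_{-1}$ and $Y_n=Y_{n-1}+L_n$. Write $y=(y_1,y_\perp)\in\R\times\R^6$. Let $\iota_n$ embed $\R^3$ as the first half of the $y_\perp$ coordinates if $n$ is even, and as the second half if $n$ is odd. The \emph{sites} of generation $n\ge-1$ are the point $o_n=Y_ne_1$ and the points
\[
o_n+\frac{S_+T_+}{J_+}\,\iota_n(i),\qquad i\in\{1,\dots,J_+\}^3 .
\]
Their mutual distances are $\gtrsim N^{99}$.

A \emph{regular packet} of generation $n\ge0$ is a pair $k=(p,p')$, where $p\ne o_{n-1}$ is a site of generation $n-1$ and $p'$ is any site of generation $n$. It is a \emph{wall} packet if the index $i_1$ of $p$ is even, and a \emph{core} packet otherwise. The \emph{probe} is the pair $(p,p')=(o_{n-1},0)$.

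The velocity of a packet is $u_k=(p'-p)/T$. For regular packets, $u_{k,1}=R$ and $|u_{k,\perp}|\lesssim K^CS$. For the probe, $u_k=-(Y_{n-1}/T)e_1$. In both cases $R_-\ll|u_k|\lesssim R$.

The $J^3$ packets arriving at a site $p'$ have velocities in a cubic lattice of spacing $S/J\gg N^3/T$ and diameter at most $2S$. Hence, for $b\ge1$, the number of their centers $p'+(t-t_n)u_k$ within distance $O(b+N^3|t-t_n|/T)$ of a given point is
\begin{equation}\label{count}
\lesssim J^3\theta_b(t),\qquad \theta_b(t):=\Big(1+\frac{S|t-t_n|}b\Big)^{-3}+J^{-3},\qquad\text{and}\qquad\int_{W_n}\theta_b\,dt\lesssim\frac bS .
\end{equation}

Each packet has a radius $r_k$, a blur $s_k$ and a smooth profile $0\le g_k(y)\lesssim 1$.
\begin{itemize}
\item For wall packets, $r_k=\ell$, $s_k=\mu\ell$ and $g_k=g^1(y_1/w)\,g^2(y_\perp/w)$. Here $g^1\ge0$ is supported in $[-1,1]$ and has integral $1$. The function $g^2\ge0$ is supported in $B_2$ and equals $1-|y_\perp|^2/12$ on $B_1$, so that $\Delta g^2=-1$ there.
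\item For core packets and the probe, $r_k=s_k=\mu^3\ell$ and $g_k=g^3(y_1/(5w))\,g^3(|y_\perp|/N^{2/3})$. Here $g^3\ge0$ is supported in $[-2,2]$ and equals $1$ on $[-1,1]$.
\end{itemize}
Let $\chi$ on $\R^d$ and $\zeta$ on $\R^m$ be smooth radial probability densities which are positive exactly on the open unit ball, and let $\zeta_s=s^{-m}\zeta(\cdot/s)$. For an amplitude $a_k>0$, put
\[
F_k(x,v)=a_k\,\chi(x-p)\,T^d\,g_k\big(T(v-u_k)_y\big)\,\zeta_{s_k}(Tv_z).
\]
For $n\ge1$ the initial distribution of the packet is $F_k(x+t_{n-1}v,v)$. Free transport would bring it to $p$ at time $t_{n-1}$.

Generation $0$ has no lens to cross, so we focus it by hand. Let $0\le\vartheta\le1$ be smooth, supported in $[\frac18,1]$ and equal to $1$ on $[\frac14,\frac12]$. For a packet of any generation, the \emph{ideal kick} is
\[
I_k^{id}(\xi)=\frac1T\,\vartheta\Big(\frac{|\xi_z|}{\mu_-\ell_-}\Big)\Big(\frac{r_k}4-|\xi_z|\Big)\Big(0,\frac{\xi_z}{|\xi_z|}\Big),\qquad \xi=(\xi_y,\xi_z).
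\]
For $n=0$ the initial distribution is $F_k(x,v-I^{id}_k(x-p))$.

A \emph{particle} of the packet consists of a point $(\hat x,\hat v)$, distributed according to $F_k$, and an independent path $\beta$. Put
\[
\xi=\hat x-p+\int_0^{t_{n-1}}\beta\,dt,\qquad\eta=T(\hat v-u_k).
\]
The particle is \emph{good} if $\|\beta\|\le K_-$; then $|\xi|\le2K_-$. It is \emph{inner} if it is good and $|\xi_z|<\ell_-$. The variable $\eta$ is independent of $(\xi,\beta)$. Let $\pi$ be the probability law of $\xi$, restricted to the event that the particle is inner. It is symmetric. By the properties of $\chi$,
\begin{equation}\label{pi}
\pi(|\xi_z|\le r)\asymp\pi(r/2\le|\xi_z|\le r)\asymp r^m\qquad\text{for }r\le\ell_- .
\end{equation}

\section{The linear equation in a prescribed field}

\subsection{Focusing kicks and model densities}

\begin{definition}\label{def:focus}
Let $I$ be a continuous symmetric vector field on $\{|\xi|\le2K_-\}$. Put $\Xi(\xi)=\xi+TI(\xi)$, $r=|\xi_z|$ and, for $r>0$, $Z=\Xi_z\cdot\xi_z/r$. We say that $I$ is \emph{focusing} for the packet $k$ if
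\begin{itemize}
\item[(F1)] $|\Xi_y|\le w/10$;
\item[(F2)] $Z\ge-\ell$, and $Z\ge r-\ell$ for $r\ge\ell_-$;
\item[(F3)] $|Z|\le r_k/4$ for $\mu_-\ell_-/4\le r\le\mu_-\ell_-/2$;
\item[(F4)] for a wall packet, $Z\ge2\mu\ell$ whenever $r\ge\ell$.
\end{itemize}
\end{definition}
These conditions are convex in $I$, and $I_k^{id}$ satisfies them. Given a focusing kick, we define the \emph{model density}
\begin{equation}\label{model}
\rho_k^\flat(t,x)=a_k\int(g_k\otimes\zeta_{s_k})\big(x-p'-(t-t_n)u_k-\Xi(\xi)\big)\,d\pi(\xi),\qquad t\in W_n .
\end{equation}
This is the density of the inner particles if each is placed at $p'+(t-t_n)u_k+\Xi(\xi)+\eta$. Its transverse density, mass and potential are
\[
\varrho_k(z)=a_k\int\zeta_{s_k}(z-\Xi_z)\,d\pi,\qquad M_k=\int\varrho_k\asymp a_k\ell_-^m,\qquad\Phi_k=G_m*\varrho_k .
\]
The function $\Phi_k$ is radial and nonincreasing. From \eqref{pi}, (F3) and (F4) we get
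\begin{gather}
\varrho_k\lesssim M_ks_k^{-m},\qquad \bar\Phi_k(r)\lesssim M_k\max(r,s_k)^{2-m},\qquad \bar\varrho_k(r)\gtrsim \frac{M_k}{K_-r^m}\quad(r\ge r_k),\label{prof1}\\
\varrho_k(z)\gtrsim \frac{M_k}{K_-r_k^m}\quad\text{for }|z|\le r_k/4\qquad\text{(core packets and probe)},\label{prof2}\\
\varrho_k(z)\lesssim K_-^{-m}M_ks_k^{-m}\quad\text{for }|z|<\mu\ell\qquad\text{(wall packets)}.\label{prof3}
\end{gather}
Indeed, the annulus in (F3) carries a fraction $\asymp\mu_-^m=1/K_-$ of $\pi$, which gives the lower bounds. By (F4), only $|\xi_z|<\ell=\ell_-/K_-$ contributes to \eqref{prof3}.

We now choose the amplitudes. All packets $k'$ leaving a site $p'$ of generation $n$ have the same $u_{k',1}$ and the same $r_{k'}$. Put
\[
\hat R_{p'}=|u_{k',1}-R|,\qquad U_{p'}=\frac{m\,w\,\hat R_{p'}}{c(t_n)\,T_+}=K^{O(1)}\frac RT,\qquad\kappa_{p'}=\frac{c_1r_{k'}}{\mu\ell}.
\]
The small constant $c_1=c_1(d)>0$ is fixed in the proof of Proposition \ref{prop:lens}. Note that $K^{-2}\lesssim\kappa_{p'}\le K^{-1/2}$. Given the kick of $k=(p,p')$, we determine $a_k$ by
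\begin{equation}\label{amp}
\begin{aligned}
\Phi_k(0)&=2J^{-3}(1-\kappa_{p'})U_{p'}&&\text{(wall)},\\
M_k&=2J^{-3}\kappa_{p'}U_{p'}w^{-2}(\mu\ell)^m&&\text{(core)},\\
M_k&=N^{10}r_k^m&&\text{(probe)}.
\end{aligned}
\end{equation}
For a wall packet, \eqref{prof1} gives $\Phi_k(0)\gtrsim M_k\ell^{2-m}/K_-$. Also $(\ell/s_k)^m\le K^3$ for all packets. With $Q:=R/(TJ^3)$ we obtain
\begin{equation}\label{size}
a_k\Big(\frac{\ell_-}{s_k}\Big)^m\asymp M_ks_k^{-m}\lesssim
\begin{cases}K^CN^2Q&\text{(wall)},\\ K^CQ&\text{(core)},\\ N^{10}&\text{(probe)}.\end{cases}
\end{equation}
Since $\ell_-/s_k\ge K_-$, \emph{the amplitudes $a_k$ and the total mass of generation $n$ are negligible}. So is the right-hand side of \eqref{prof3}.

\subsection{Admissible densities}

Put $\omega_n(t)=N^{28}(R/T)\,\theta_N(t)$. Since $t_*-t_{n-1}\le2T$,
\begin{equation}\label{omega}
\int_{t_{n-1}}^{t_*}\omega_n\,dt\lesssim\frac{N^{30}}T,\qquad\int_{[t_{n-1},t_*]\setminus W_n}\omega_n\,dt\lesssim\frac{N^{-46}}T,\qquad \omega_n\lesssim N^{128}\ \text{ for }t\ge t_n+\frac{T_+}2 .
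\end{equation}
Define the moving slab and the region
\[
\Sigma_n=\big\{t\ge t_n-T/2,\ |y_1-Y_n-R(t-t_n)|\le N^4\big\},\qquad D_n=\{t\ge t_{n-1},\ |x|\le L\}.
\]
Let $\Sigma_n^*$ and $D_n^*$ be their spatial $1$-neighborhoods. On $\Sigma_n^*$ we have $L/3\le y_1\le2L$.

Given a density $\rho_n$ with field $E_n=E[\rho_n]$, a site $p$ of generation $n$, and a packet $k$ which leaves $p$ or arrives at $p$, define the kick
\begin{equation}\label{kick}
I_{p,k}(\xi)=\int_{W_n}E_n\big(t,p+\xi+(t-t_n)u_k\big)\,dt .
\end{equation}

\begin{definition}
For $n\ge0$, let $\B_n$ be the set of symmetric functions $\rho_n\ge0$ on $[0,t_*)\times\R^d$ such that
\begin{itemize}
\item[(B1)] $\rho_n\le\omega_n\mathbf 1_{\Sigma_n}+N^{40}\mathbf 1_{D_n}+R^{-5}\langle x\rangle^{-2}$ and $\int\langle x\rangle^2\rho_n\,dx\le R^{-5}$;
\item[(B2)] $\int_{W_n}\|E_n\|_{L^\infty}dt\le N^3/T$;
\item[(B3)] for each site $p$ of generation $n$ and each packet $k$ leaving $p$, the kick $I_{p,k}$ is focusing;
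\item[(B4)] for each such $p$ and each packet $k$ arriving at $p$, we have $(I_{p,k})_z(\xi)\cdot\xi_z\ge-|\xi_z|\,\ell/T$ for $|\xi|\le N^4$.
\end{itemize}
\end{definition}
Condition (B3) says that the lens focuses the next generation. Condition (B4) says that it does not focus itself. By (B1) and Lemma \ref{lem:Poisson},
\begin{align}
|E_n(t,x)|&\lesssim\omega_n\mathbf 1_{\Sigma_n^*}+N^{40}\mathbf 1_{D_n^*}+R^{-5}\langle x\rangle^{-2},\label{E1}\\
|E_n(t,x)-E_n(t,x')|&\le N\omega_n(t)\,\big(|x-x'|+T\big),\qquad t\in W_n .\label{E2}
\end{align}

To make the total mass equal to one, we add a \emph{background} with initial distribution
\[
a_b\,R_0^{-d}\,\chi(x/R_0+2e_1)\,\chi(v),
\]
where $a_b\in(0,1)$ is one minus the mass of all packets. Let $\B_b$ be the set of symmetric functions with $0\le\rho_b\le R_0^{1-d}(1+|x|/R_0)^{-d-1}$. Their fields satisfy $|E_b|\lesssim R_0^{-5}\langle x\rangle^{-2}$.

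\subsection{A lens builds a lens}

\begin{proposition}\label{prop:lens}
Suppose that the regular packets of generation $n$ are given focusing kicks and the amplitudes \eqref{amp}. Let $\rho^\flat$ be the sum of their model densities, and let $E^\flat=E[\rho^\flat]$. Let $E_n$ be a symmetric field, continuous in $x$, with
\begin{equation}\label{close}
\int_{W_n}\|E_n-E^\flat\|_{L^\infty}\,dt\le N^{-10}/T .
\end{equation}
Then $E_n$ satisfies (B2), (B3) and (B4).
\end{proposition}

\begin{proof}
Let $\phi_k$ be the potential of $\rho_k^\flat$. We have $\int G_d(y,z)\,dy=G_m(z)$ and $\int|\nabla G_d(y,z)|\,dy\asymp|z|^{1-m}$. Hence
\begin{equation}\label{single}
|\nabla\phi_k|\lesssim M_ks_k^{1-m},\qquad|\Delta_y\phi_k|\lesssim w^{-2}\Phi_k(z).
\end{equation}
Charges at distance at least $1$ make a negligible contribution to the potential and its derivatives, because their mass is negligible. We drop such contributions. In particular, along the lines in \eqref{kick} only the packets arriving at $p$ matter, since the sites are $\gtrsim N^{99}$ apart and $K^CS\tau\le N^{40}$. The subscripts $\mathrm w$ and $\mathrm c$ denote sums over the wall and core packets arriving at $p$. We omit the index $p$ of $U$, $\kappa$ and $\hat R$.

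\emph{Step 1: (B2).} By \eqref{single}, \eqref{size} and \eqref{count},
\[
\|E^\flat(t)\|_{L^\infty}\lesssim K^C\frac RT\big(N\theta_w+N^{-1}\theta_{N^{2/3}}\big).
\]
Since $R/S=N$, the integral over $W_n$ is $\lesssim K^CN^2/T$.

\emph{Step 2: (B3).} Let $k'$ leave $p$. It belongs to generation $n+1$, so we check Definition \ref{def:focus} with shifted indices. Let $|\xi|\le2K$ and $r=|\xi_z|$.

Relative to an arriving packet $k$, the line in \eqref{kick} has speed $\hat R$ in $y_1$ and slope $O(K^C/N)$ in $y_\perp$. Along every line with this velocity, $\int|\nabla g_k|\,dt\lesssim1/\hat R$. If the line passes within $w/2$ of the center of $g_k$, then also
\[
\int g_k\,dt\asymp\frac w{\hat R},\qquad\int|\Delta g_k|\,dt\lesssim\frac1{w\hat R},\qquad\int\Delta g_k\,dt=-\frac{1+O(K^C/N)}{w\hat R}\quad\text{(wall)}.
\]
The last identity follows from $\Delta g^2=-1$ and $\int(g^1)''=0$.

Now $\phi_k$ is a superposition of translates of $g_k$ in $y$. The translations come from \eqref{model} and from the part $|y|\le1$ of $G_d$. By (F1) they are at most $w/10+1$, and $|\xi|\ll w$. So the formulas above apply to each translate.

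Since $\Phi_{\rm w}(0)=(1-\kappa)U$ and $\Phi_{\rm c}(0)\lesssim K^CN^{-2}U$, we get
\[
|\Xi_y|\lesssim K+T_+U/\hat R\lesssim w\ll w_+ .
\]
This is (F1). By Lemma \ref{lem:Poisson}(iii), the definition of $U$ and \eqref{close},
\begin{equation}\label{Z}
Z=r\Big[1-\Big(1+O\Big(\frac{K^C}N\Big)\Big)\frac{\bar\Phi_{\rm w}}U+\Theta\,\frac{w^2}U\big(\bar\varrho_{\rm w}+\bar\varrho_{\rm c}\big)+O\Big(\frac{\bar\Phi_{\rm c}}U\Big)\Big]+O(N^{-10}),\qquad\Theta\asymp1 .
\end{equation}
For $r\le2K$, \eqref{prof1} and \eqref{prof2} give $w^2\bar\varrho_{\rm c}\gtrsim K\bar\Phi_{\rm c}$. So the last term in the bracket is absorbed by the one before it. In the same way, $w^2\bar\varrho_{\rm w}\gtrsim K\bar\Phi_{\rm w}$ for $r\ge\ell$. Therefore
\begin{equation}\label{Z1}
Z\ge r-O(N^{-10})\qquad\text{for }r\ge\ell .
\end{equation}
For every $r$ we have $\bar\Phi_{\rm w}\le(1-\kappa)U$, and $\kappa\gg K^C/N$. Using \eqref{amp}, \eqref{prof2} and $1/K_-=\mu_-^m$, we find
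\begin{equation}\label{Z2}
Z+O(N^{-10})\gtrsim\kappa\,r\Big[1+\Big(\frac{\mu_-\mu\,\ell}{\max(r,\mu^3\ell)}\Big)^m\Big].
\end{equation}
Now (F2) follows from \eqref{Z1} and \eqref{Z2}.

For (F4), let $k'$ be a wall packet, so that $\kappa\mu\ell=c_1\ell_+$. If $r\ge\mu^3\ell$, the right-hand side of \eqref{Z2} is at least $\kappa\mu_-\mu\ell=c_1\mu_-\ell_+$. If $\ell_+\le r\le\mu^3\ell$, it is at least $\kappa rK\ge\kappa\ell\ge c_1\ell_+$. Both bounds are much larger than $\mu_+\ell_+$ when $N_0$ is large.

For (F3), let $\mu\ell/4\le r\le\mu\ell/2$. By \eqref{prof3}, both $\bar\varrho_{\rm w}$ and $\Phi_{\rm w}(0)-\bar\Phi_{\rm w}$ are negligible. By \eqref{amp}, $w^2\bar\varrho_{\rm c}/U\lesssim\kappa$. So \eqref{Z} gives $|Z|\le C_d\,\kappa\mu\ell=C_d\,c_1r_{k'}$, with $C_d$ independent of $c_1$. We fix $c_1\le1/(4C_d)$.

\emph{Step 3: (B4).} The line now moves with one of the arriving packets. In Lemma \ref{lem:Poisson}(iii), only the term $\overline{\Delta_y\phi}$ can point inward. Put $h(r)=\min(1,\ell/r)$. By \eqref{single}, \eqref{prof1}, \eqref{size} and \eqref{count}, the inward impulses of the wall and core packets satisfy
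\[
A_{\rm w}\lesssim K^C\frac NT\,r\,h^{m-2},\qquad A_{\rm c}\lesssim K^C\frac{N^{-1/3}}T\,r\,h^{m-2}\ll\frac\ell T .
\]
It remains to deal with $A_{\rm w}$. If $|\xi_1|>4w$, the line stays away from all wall packets. If $r\ge N^{1/4}\ell$, then $A_{\rm w}$ is negligible. If $|\xi_\perp|\ge N^{2/3}/2$, the line meets wall packets only when $S|t-t_n|\gtrsim N^{2/3}$. This gains a factor $K^CN^{-4/3}$ in $\int\theta_w\,dt$, so that $A_{\rm w}\ll\ell/T$.

In the remaining case, the line stays in the region where every core profile equals $1$ as long as $S|t-t_n|\le N^{2/3}/10$. By \eqref{prof2} and \eqref{amp}, the outward impulse of the core packets is then
\[
\gtrsim r\,\bar\varrho_{\rm c}(r)\,\frac{N^{2/3}}S\gtrsim K^{-C}\frac{N^{5/3}}T\,r\,h^m .
\]
This exceeds $A_{\rm w}$, because $h^2\ge N^{-1/2}$. Together with \eqref{close}, this proves (B4).
\end{proof}

\subsection{The characteristics}

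Fix an element of $\B:=\B_b\times\prod_{n\ge0}\B_n$ and let $E=E_b+\sum_nE_n$. On $[0,t]$ with $t<t_*$ this field is bounded and log-Lipschitz in $x$. So, for each path $\beta$, equation \eqref{char} defines a flow which preserves Lebesgue measure in phase space.

For a packet $k=(p,p')$ we use the kick $I_{p,k}$ if $n\ge1$, and $I_k^{id}$ if $n=0$. It is focusing by (B3). It determines $\Xi$ and, through \eqref{amp}, the amplitude $a_k$.

\begin{lemma}\label{lem:all}
Particles of generation $n$ satisfy $|x(t)|+|v(t)|\lesssim R_n+\|\beta\|$ on $[0,t_*)$. Background particles satisfy $|v(t)|\lesssim1+\|\beta\|$ and $|x(t)|\lesssim R_0+\|\beta\|$.
\end{lemma}
\begin{proof}
By \eqref{E1} and \eqref{omega}, the slab $\Sigma_j^*$ gives a total impulse $\lesssim N_j^{130}$. All the other terms together give $O(1)$. Until a particle of generation $n$ first meets a slab of index at least $j$, it therefore satisfies $|x|+|v|\lesssim R_n+\|\beta\|+N_j^{130}$. Such a meeting requires $y_1\ge N_j^{200}/3$, hence $N_j^{200}\lesssim R_n+\|\beta\|$. Summing the impulses over these $j$ gives the claim. Background particles start with $y_1<0$ and $|v|\le1$, so the same argument applies with $R_n$ replaced by $1$.
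\end{proof}

\begin{lemma}\label{lem:good}
A good particle of a packet $k=(p,p')$ of generation $n$ satisfies:
\begin{itemize}
\item[(i)] $|v(t)-u_k|\lesssim N^3/T$ on $[0,t_*)$;
\item[(ii)] $x(t)=p'+(t-t_n)u_k+\Xi(\xi)+\eta+O(N^{-45})$ for $t\in W_n$;
\item[(iii)] $v_z(t)$ is within distance $O(\ell_-/T)$ of the line $\R z(t)$. This distance is $O(\ell/T)$ if $t\le t_n-T/2$ or if $|\xi_z|\ge\ell_-$.
\end{itemize}
\end{lemma}
\begin{proof}
We argue on the largest interval on which $|v-u_k|\le N^4/T$. Part (i) will show that it is all of $[0,t_*)$. We treat $n\ge1$. For $n=0$ the passage through $W_{n-1}$ is replaced by the ideal kick, and the rest is the same.

\emph{Step 1: residual forces.} We claim that, apart from the slab terms of $E_{n-1}$ and $E_n$, the terms in \eqref{E1} and $E_b$ give a total impulse at most $N^{-50}$.

The terms with $\langle x\rangle^{-2}$ give $O(1/|u_k|)$, since $y_1$ moves monotonically at speed $\asymp|u_k|$. For $t\le t_{n-1}-T_-/2$ the particle has $|y_1|\ge10L_-$, because $|u_k|\gg R_-$. So it meets no $\Sigma_j^*$ or $D_j^*$ before that time. Afterwards:
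\begin{itemize}
\item It crosses $\Sigma_j^*$, $j\le n-2$, in a time $\lesssim N_j^4/|u_k|$, while $\omega_j\lesssim N_j^{128}$ by \eqref{omega}.
\item It never reaches $\Sigma_j^*$ with $j>n$, since $y_1\lesssim L$.
\item It spends a time $\lesssim L_j/|u_k|$ in $D_j^*$ if $j<n$, and a time $\lesssim T_j$ if $j\ge n$.
\end{itemize}
The resulting impulses sum to $O(K^CN^{-60})$, which proves the claim. The displacement they cause is $\lesssim|u_k|^{-1}+N^{-50}T_-\le T$.

\emph{Step 2: the two kicks.} By Step 1, until the particle enters $\Sigma_{n-1}^*$ it stays within $O(T)$ of its trajectory for $E=0$. It then crosses $\Sigma_{n-1}^*$ once, at times $t_{n-1}+O(N^4/|u_k|)$, which lie well inside $W_{n-1}$. On $W_{n-1}$ we have
\[
x(t)=p+\xi+(t-t_{n-1})u_k+O(T).
\]
By \eqref{E2} and \eqref{omega}, on any subinterval of $W_{n-1}$ the impulse of $E_{n-1}$ equals the corresponding part of the integral $I_{p,k}(\xi)$, up to $O(N^{31})$.

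Outside $W_n$, the slab term of $E_n$ gives an impulse $\lesssim N^{-46}/T$. Inside $W_{n-1}$ and $W_n$ the impulses are bounded by (B2). This proves (i). Integrating the velocity from $t_{n-1}$ to $t\in W_n$ gives (ii).

By (ii), \eqref{E2} and \eqref{omega}, for a regular packet the impulse of $E_n$ on any subinterval of $W_n$ equals the corresponding part of $I_{p',k}(\Xi(\xi)+\eta)$, up to $O(N^{-14}/T)$. Here $|\Xi(\xi)+\eta|\le N^4$ by (B2). The probe never meets $\Sigma_n^*$, so it receives no second kick.

\emph{Step 3: proof of (iii).} The noise, the initial value of $v_z$ and all the velocity errors above are $O(\ell/T)$. Put $z_0=\xi_z$ and $z_1=(\Xi(\xi)+\eta)_z$. By symmetry, the $z$-component of any part of the first kick is a multiple of $z_0$. Comparing with the axis $z=0$ by \eqref{E2}, we can write it as $\lambda z_0+O(\ell/T)$ with $|\lambda|\lesssim N^{31}/T$. The same holds for the second kick, with $z_1$. Since $z(t)=z_0+O(T)$ on $W_{n-1}$, (iii) holds up to the end of $W_{n-1}$.

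For the free flights we use the following observation. Let $b\ge\ell/T$ and $|\lambda|\lesssim N^{31}/T$. Suppose that $z(s)=z_*+O(N^{-45})$, that $v_z=\lambda z_*+O(b)$ on $[s,t]$, and that $1+\lambda(t-s)\ge1/2$. Then integration gives
\begin{equation}\label{laminar}
v_z(t)=\frac{\lambda}{1+\lambda(t-s)}\,z(t)+O(b).
\end{equation}

Between $W_{n-1}$ and $W_n$ we apply this with $z_*=z_0$. By (F2) we may take $\lambda\ge-1/T$ and $b=\ell/T$, which covers $t\le t_n-T/2$. Again by (F2), we may take $\lambda\ge0$, with $b=\ell/T$ if $|\xi_z|\ge\ell_-$ and with $b=\ell_-/T$ otherwise. This covers the times up to $W_n$.

At the start of $W_n$, \eqref{laminar} shows that $v_z$ is a nonnegative multiple of $z_1$, with coefficient $O(1/T)$, up to $O(b)$. During $W_n$ a further multiple of $z_1$ is added, while $z(t)=z_1+O(N^{-45})$. By (B4), at the end of $W_n$ the total coefficient may again be taken nonnegative. A last application of \eqref{laminar}, with $z_*=z_1$, finishes the proof.
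\end{proof}

\subsection{The transported densities}

Let $\tilde\rho_n$ and $\tilde\rho_b$ be the spatial densities of generation $n$ and of the background, transported by \eqref{char} in the field $E$ and averaged over the noise.

\begin{proposition}\label{prop:inv}
We have $\tilde\rho_b\in\B_b$, and $\tilde\rho_n\in\B_n$ for all $n\ge0$.
\end{proposition}
\begin{proof}
Symmetry is inherited from the data, the field and the law of $\beta$. The flow preserves volume. So the spatial density of any set of particles is at most the supremum of their initial distribution times the volume of their possible velocities. By Lemma \ref{lem:all},
\[
\tilde\rho_b\lesssim R_0^{-d}\,\mathbb E\big[(1+\|\beta\|)^d\,\mathbf 1_{|x|\lesssim R_0+\|\beta\|}\big]\lesssim R_0^{-d}(1+|x|/R_0)^{-d-1}.
\]

Next we prove (B1). The moment bound follows from Lemma \ref{lem:all}, since the mass is negligible. For the pointwise bound, note that $\|F_k\|_{L^\infty}\lesssim a_kT^ds_k^{-m}$.

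The particles which are not good contribute to $\langle x\rangle^2\tilde\rho_n$ at most a constant times
\[
\sum_k\|F_k\|_{L^\infty}\,\mathbb E\big[(R+\|\beta\|)^{d+2}\,\mathbf 1_{\|\beta\|>K_-}\big].
\]
This is smaller than any power of $1/N$, by the Gaussian tails.

For good particles we use Lemma \ref{lem:good}(i) in the seven $y$ directions and in the direction of $z$. In the other $m-1$ directions we use Lemma \ref{lem:good}(iii). The particles for which the bound $O(\ell/T)$ holds have density
\begin{equation}\label{dilute}
\lesssim\sum_ka_kT^ds_k^{-m}\Big(\frac{N^3}T\Big)^8\Big(\frac\ell T\Big)^{m-1}\lesssim N^C\sum_ka_k .
\end{equation}
This is negligible, and these particles lie in $|x|\lesssim R$.

There remain the inner particles at times $t\ge t_n-T/2$. In the same way, those of one packet have density $\lesssim N^{25}a_k(\ell_-/s_k)^m$. By \eqref{size}, this is $\lesssim N^{35}$ for the probe, which lies in $D_n$, and $\lesssim K^CN^{27}Q$ for a regular packet. By Lemma \ref{lem:good} and (F1), the good particles of a regular packet satisfy
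\[
\big|y(t)-\big(p'+(t-t_n)u_k\big)_y\big|\lesssim N+N^3|t-t_n|/T .
\]
In particular, they lie in $\Sigma_n$. In the range of $\iota_n$, the center of the packet has the coordinates of $(1+(t-t_n)/T)\,p'$, and this factor is at least $1/2$. So all packets covering a given point have the same $p'$. By \eqref{count} there are $\lesssim J^3\theta_N$ of them. Their total density is $\lesssim K^CN^{27}(R/T)\theta_N\ll\omega_n$. This proves (B1).

Finally, we verify \eqref{close} for $E[\tilde\rho_n]$. On $W_n$, the particles which are not inner have negligible density and mass, by the estimates above. The field of the probe is $\lesssim N^{35}$. The inner particles of the regular packets are within $O(N^{-45})$ of their positions in \eqref{model}, by Lemma \ref{lem:good}(ii). Their density is at most $\omega_n$, and so is $\rho^\flat$, by \eqref{size} and \eqref{count}. Lemma \ref{lem:Poisson}(ii) and \eqref{omega} give
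\[
\int_{W_n}\|E[\tilde\rho_n]-E^\flat\|_{L^\infty}\,dt\lesssim N^{-44}\int_{W_n}\omega_n\,dt+N^{35}\tau\lesssim N^{-14}/T .
\]
Proposition \ref{prop:lens} now yields (B2)--(B4).
\end{proof}

\section{The nonlinear Vlasov-Poisson-Fokker-Planck system}

\subsection{A self-consistent field}

\begin{proposition}\label{prop:fix}
The map $\Gamma:\B\to\B$, $(\rho_b,(\rho_n))\mapsto(\tilde\rho_b,(\tilde\rho_n))$, has a fixed point.
\end{proposition}
\begin{proof}
Give each factor the weak-$*$ topology of $L^\infty([0,t_*)\times\R^d)$, and give $\B$ the product topology. Under the bounds (B1), or those defining $\B_b$, weak-$*$ convergence of densities implies convergence of $\int e(t)\cdot E(t,x(t))\,dt$ for all bounded measurable $e(\cdot)$ and $x(\cdot)$. This is because $\nabla G_d$ is locally integrable and tends to zero at infinity. The left-hand side of (B2) is a supremum of such integrals. Thus all the defining conditions are closed and convex, and $\B$ is convex, compact and metrizable.

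The set $\B$ is not empty. Indeed, $0\in\B_b$. Let $\rho^\flat$ be built from the ideal kicks and extended by zero outside $W_n$. It satisfies (B1) by \eqref{size} and \eqref{count}, and (B2)--(B4) by Proposition \ref{prop:lens}.

To prove continuity, consider a convergent sequence in $\B$. The kicks \eqref{kick} converge pointwise. By dominated convergence and the lower bound in \eqref{prof1}, the amplitudes \eqref{amp} converge, and so does $a_b$. On $[0,t]$ with $t<t_*$, the total fields are uniformly bounded and uniformly log-Lipschitz, and their integrals along any fixed curve converge. By the Arzel\`a-Ascoli theorem and Osgood's uniqueness criterion, the solutions of \eqref{char} converge for each initial point and each $\beta$. Hence the transported densities converge weakly.

By Proposition \ref{prop:inv}, $\Gamma$ maps $\B$ into itself. The Schauder-Tychonoff theorem gives a fixed point.
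\end{proof}

\subsection{Blow-up}

\begin{proof}[\textbf{Proof of Theorem \ref{th:main}}]
Take a fixed point of $\Gamma$. Let $f_0$ be the sum of the initial distributions of the background and of all packets, with the corresponding amplitudes. It is a probability density.

The background and generation $0$ belong to $C_c^\infty$. For $n\ge1$, generation $n$ is supported in $|x|+|v|\lesssim R$. Since $T\le s_k$, its packets vary on scales at least of order $1$ in $x$ and in $v$. Hence its derivative of order $\alpha$ has $L^1$ norm at most $C_\alpha N^CK^{-m/2}\lesssim C_\alpha R^{-q-10}$. Summing over $n$ gives \eqref{data}.

Let $f(t)$ be the law of the solution of \eqref{char} with initial law $f_0$. At the fixed point, $E$ is the field generated by $f$. So, in the original variables, $f$ solves \eqref{VPFP}, with a field which is bounded on compact subintervals of $[0,t_*)$. By It\^o's formula it satisfies \eqref{mild} in $L^1$. For a given bounded field, \eqref{mild} is a linear equation which is uniquely solvable both in $L^1$ and in $\X$. Therefore $f$ is the solution of Theorem \ref{th:local}, up to the time corresponding to $t_*$.

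Let $k$ be the probe of generation $n$. By \eqref{prof2}, \eqref{amp} and (F1), we have $\rho_k^\flat(t_n,x)\gtrsim N^{10}/K_-$ for $|x|\le r_k/4$. By Lemma \ref{lem:good}(ii), the particles are within $O(N^{-45})$ of their model positions, and $N^{-2}\le r_k\le N^{-1}$. All other charges are nonnegative. Hence the total density satisfies
\[
\int_{|x|\le r_k}\rho(t_n,x)\,dx\gtrsim N_n^9\,r_k^d .
\]
It follows that $\sup_{|x|\le r_k}\rho(t_n,x)\gtrsim N_n^9$. By the divergence theorem,
\[
\max_{|x|=r_k}|\nabla\phi(t_n,x)|\gtrsim N_n^9\,r_k\ge N_n^7 .
\]
The transformation of Section \ref{sec:red} changes lengths, densities and fields only by bounded factors. By \eqref{Xfield}, the solution cannot be continued in $\X$. So $t_{max}$ is the finite time corresponding to $t_*$, and the times corresponding to $t_n$ have the stated property.
\end{proof}

\end{document}
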